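# K-CYCLES, INTEGRAL CURRENTS AND THE DIXMIER VOLUME

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $d^+$-summable $K$-cycles over commutative algebras, with no regularity, order one or finiteness condition. We prove that the character of such a $K$-cycle is an integral cycle in the sense of Federer and Fleming. Its mass measure is dominated by the Dixmier trace measure, with the sharp constant. On a Riemannian manifold, equality forces the trace property on the whole algebra $\Omega(\mathcal A)$ of universal forms, and the trace is then that of the Clifford bundle. Conversely, every compactly supported integral cycle in $\mathbf R^n$ is the character of a $K$-cycle, and its mass is the infimum of the Dixmier volumes of the $K$-cycles having this character.

## Introduction

Let $M$ be a closed Riemannian spin manifold of dimension $d$, with Dirac operator $D$. In Connes' theory [5] both kinds of integration over $M$ are expressed by operators. Functions are integrated by a Dixmier trace:
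$$\int_M f\,d\mathrm{vol}=c(d)\,\varphi(f),\qquad \varphi(b):=\tau_\omega(b|D|^{-d}),\qquad c(d):=2^{\lceil d/2\rceil}\pi^{d/2}\,\Gamma(\tfrac d2+1).$$
Forms of degree $d$ are integrated by the character of the Fredholm module $F=D|D|^{-1}$.

Both functionals make sense for every $d^+$-summable $K$-cycle, and one would like to know what they measure in this generality. Cipriani, Guido and Scarlatti [3] proved Connes' statement that $\varphi$ is always a hypertrace on the algebra $\mathcal A$. They also showed that the trace property extends to $\Omega(\mathcal A)$ under regularity conditions, and can fail without them. The theorems which give the two functionals a geometric meaning rely on regularity as well. This is the case for Connes' formula for the Hochschild class of the character ([5, IV.2], [14]). It is also the case for his reconstruction theorem [6], which needs order one, orientability and finiteness in addition.

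We show that, for commutative algebras, the $K$-cycle assumption alone leads exactly to the integral cycles of geometric measure theory. The character is always integration over an oriented $d$-rectifiable set with integer multiplicities. The area of this set, counted with multiplicity, is dominated as a measure by $c(d)\varphi$ (Theorem 1.2 and Corollary 1.7).

It follows that on a Riemannian manifold no $K$-cycle of nonzero degree, compatible with the metric, has smaller volume than a Dirac operator. In Section 2 we prove that $K$-cycles of least volume have the trace property on $\Omega(\mathcal A)$. Thus a variational condition can replace the regularity assumed in [3].

Section 3 contains the converse. Every compactly supported integral cycle $T$ in $\mathbf R^n$, however singular, is the character $T_D$ of a $K$-cycle, and
$$\mathbf M(T)=\inf\big\{c(d)\,\tau_\omega(|D|^{-d})\ :\ T_D=T,\ \|[D,\ell]\|\le|\ell|\text{ for all linear }\ell\big\}.$$
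These statements concern the current itself, which is much finer than its homology class.

Index theory and currents were related by Helton and Howe [9]. Carey and Pincus [2] attached rectifiable currents to certain algebras with trace class commutators, a setting which corresponds to $d=1$.

Several known ideas enter our proofs. Lemma 1.4 is in substance due to Connes and Moscovici [7], who retracted the cocycle of [10]; we give a short direct proof. The operator $L$ of Section 1 is a Dirac operator with a Clifford potential, like the spectral localizer of [11]. Treating slices as functions of bounded variation is an idea of Jerrard and Soner, developed in [1]. The comparison of cubical approximations at consecutive scales is used as in [17].

## 1. Currents defined by K-cycles

Let $d\ge1$ be an integer. A $K$-cycle $(\mathcal A,D,\mathcal H)$ consists of a $*$-algebra $\mathcal A$ acting on $\mathcal H$ and a selfadjoint operator $D$ with compact resolvent, such that each $a\in\mathcal A$ preserves the domain of $D$ and $[D,a]$ is bounded. As in [3], we take $D$ invertible. We call the $K$-cycle $d^+$-summable if $\sigma_k(|D|^{-d})=O(\log k)$, where $\sigma_k$ is the sum of the $k$ largest singular values. Then $|D|^{-1}$ lies in the Schatten class $\mathcal L^p$ for all $p>d$. We fix an arbitrary Dixmier trace, given on positive operators by $\tau_\omega(b)=\omega(\sigma_k(b)/\log k)$.

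For even $d$ the $K$-cycle carries a grading $\gamma$, commuting with $\mathcal A$ and anticommuting with $D$. For odd $d$ we put $\gamma=1$.

The formula $[F,a]=-\frac1\pi\int_{\mathbf R}(D+is)^{-1}[D,a](D+is)^{-1}ds$ gives $\pm i[F,a]\le\|[D,a]\|\,|D|^{-1}$ for $a=a^*$ (cf. [13]). Hence
$$\|[F,a]\|_p\le\|[D,a]\|\,\|D^{-1}\|_p.\tag{1.1}$$
We also recall from [3, (1.1)] that $\|[g(D),a]\|\le C_g\|[D,a]\|$ when $g'$ has integrable Fourier transform.

**1.1 Definition.** *A $K$-cycle on $\mathbf R^n$ is a $d^+$-summable $K$-cycle over $C^\infty(\mathbf R^n)$, acting by the functional calculus of commuting bounded selfadjoint operators $x_1,\dots,x_n$. It is contractive if $\|[D,\ell]\|\le|\ell|$ for every real linear function $\ell$. With $\zeta=i^{d(d+1)/2}$, its current is*
$$T_D(f_0\,df_1\wedge\dots\wedge df_d):=\frac{\zeta\,c(d)}{2\,d!}\sum_{\sigma\in S_d}\operatorname{sgn}\sigma\ \operatorname{Tr}\big(\gamma F[F,f_0][F,f_{\sigma1}]\cdots[F,f_{\sigma d}]\big).\tag{1.2}$$

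**Remark.** This is the antisymmetrization of Connes' character, which is a continuous cyclic cocycle. It is therefore a closed de Rham current [4, Part II], supported in the joint spectrum of the $x_i$. By (1.1) and interpolation, the right side of (1.2) is continuous when the $f_j$ converge in norm with $\|[D,f_j]\|$ bounded. Commuting selfadjoint elements of any $d^+$-summable $K$-cycle define a $K$-cycle on $\mathbf R^n$, which becomes contractive after rescaling $D$.

An *integral $d$-cycle* is a closed current $T(\alpha)=\int_E m\,\langle\alpha,\vec T\rangle\,d\mathcal H^d$. Here $E$ is a bounded countably $d$-rectifiable set, $\vec T$ orients its tangent planes, and $m$ is integer valued and integrable. We write $\|T\|=|m|\mathcal H^d|_E$ and $\mathbf M(T)=\|T\|(\mathbf R^n)$; see [8]. Let $\mu$ be the measure defined by $\int f\,d\mu=\varphi(f)$.

**1.2 Theorem.** *The current $T_D$ of a contractive $K$-cycle on $\mathbf R^n$ is an integral $d$-cycle, and*
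$$\|T_D\|\le c(d)\,\mu.$$

We need some notation and four lemmas. Let $N=2^{\lceil d/2\rceil}$, and let $e_0,\dots,e_d$ be anticommuting selfadjoint unitaries on $\mathbf C^N$. Put
$$u_j=e_0e_j,\qquad e_*=(-1)^d\zeta^{-1}u_1\cdots u_d.$$
Then $\gamma\otimes e_*$ is a grading of $\mathcal H\otimes\mathbf C^N$, for which $De_0,e_1,\dots,e_d$ are odd. We denote its supertrace by $\operatorname{Str}$. We shall repeatedly use that $\operatorname{tr}(e_*u_{j_1}\cdots u_{j_k})=0$ unless each of $1,\dots,d$ occurs an odd number of times. In particular $k$ must be one of $d,d+2,\dots$

Fix real smooth functions $f,a_1,\dots,a_d$. For $\varepsilon,\kappa>0$ and $y\in\mathbf R^d$ set
$$L=\varepsilon De_0+\kappa\sum_j(a_j-y_j)e_j.$$
Computing with quadratic forms on the domain of $D$, we find
$$L^2=H+\varepsilon\kappa W,\qquad H=\varepsilon^2D^2+\kappa^2|a-y|^2,\qquad W=\sum_j[D,a_j]u_j.$$
Let $\Theta(\varepsilon)=\varepsilon^d\operatorname{Tr}e^{-\varepsilon^2D^2/2}$, so that $\varepsilon\Theta(\varepsilon)\to0$ as $\varepsilon\to0$. The Golden–Thompson inequality gives
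$$\int\operatorname{Tr}e^{-H/2}\,dy\le C(\varepsilon\kappa)^{-d}\,\Theta(\varepsilon).\tag{1.3}$$
If $\varepsilon\kappa\le1$, the same bound holds for $L^2$.

Let $\Delta_k$ be the standard simplex, of volume $1/k!$, and put
$$\langle A_0,\dots,A_k\rangle_H=\int_{\Delta_k}\operatorname{Str}(A_0e^{-s_0H}\cdots A_ke^{-s_kH})\,ds.$$
By Hölder's inequality its modulus is at most $\frac1{k!}\prod\|A_i\|\operatorname{Tr}e^{-H}$. If one entry only satisfies $A^*A\le H$, then $\|Ae^{-sH/2}\|\le s^{-1/2}$. In that case the modulus is at most $\frac2{(k-1)!}\operatorname{Tr}e^{-H/2}$ times the norms of the other entries. We write $W^{(k)}$ for $k$ consecutive entries equal to $W$.

If $\partial$ is the derivative in one of $\varepsilon,\kappa,y_j$, then Duhamel's formula and the oddness of $L$ give
$$\partial\operatorname{Str}(fe^{-L^2})=\langle[L,f],\partial L\rangle_{L^2},\qquad[L,f]=\varepsilon[D,f]e_0.\tag{1.4}$$
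Finally put $h_\varepsilon=e^{-\varepsilon^2D^2}$, $I(\varepsilon,\kappa)=\int\operatorname{Str}(fe^{-L^2})\,dy$, and
$$\begin{aligned}J(\varepsilon)&=\pi^{d/2}(-\varepsilon)^d\langle f,W^{(d)}\rangle_{\varepsilon^2D^2}\\&=\zeta N\pi^{d/2}\varepsilon^d\sum_\sigma\operatorname{sgn}\sigma\int_{\Delta_d}\operatorname{Tr}\big(\gamma fh_\varepsilon^{s_0}[D,a_{\sigma1}]h_\varepsilon^{s_1}\cdots[D,a_{\sigma d}]h_\varepsilon^{s_d}\big)\,ds.\end{aligned}\tag{1.5}$$

**1.3 Lemma.** *If $\varepsilon\kappa\le1$, then $|I(\varepsilon,\kappa)-J(\varepsilon)|\le C\varepsilon\Theta(\varepsilon)$.*

**Proof.** Expand $\operatorname{Str}(fe^{-L^2})=\sum_k(-\varepsilon\kappa)^k\langle f,W^{(k)}\rangle_H$. The terms with $k<d$ vanish. By (1.3), those with $k>d$ contribute $O(\varepsilon\kappa\Theta(\varepsilon))$ to $I$. In the term $k=d$ substitute $z=\kappa y$, so that $H=\varepsilon^2D^2+|\kappa a-z|^2$. Dominated convergence then gives $I(\varepsilon,\kappa)\to J(\varepsilon)$ as $\kappa\to0$.

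By (1.4),
$$\partial_\kappa I=\varepsilon\sum_{j,k,l}(-\varepsilon\kappa)^{k+l}\int\big\langle[D,f]e_0,W^{(k)},(a_j-y_j)e_j,W^{(l)}\big\rangle_H\,dy.$$
The matrix factors in this sum are $(-1)^k\operatorname{tr}(e_*u_{i_1}\cdots u_{i_k}u_ju_{i_{k+1}}\cdots u_{i_{k+l}})$. They vanish unless $k+l=d-1$ or $k+l\ge d+1$.

When $k+l=d-1$, all indices must be distinct, so the factor equals $\operatorname{tr}(e_*u_ju_{i_1}\cdots u_{i_{d-1}})$ whatever $k$ is. For fixed $j$, these brackets therefore add up to
$$(2\kappa^2)^{-1}\,\partial_{y_j}\big\langle[D,f]u_j,W^{(d-1)}\big\rangle_H,$$
whose integral in $y$ is zero.

Since $\kappa^2(a_j-y_j)^2\le H$, the remaining terms are bounded by
$$C\varepsilon\kappa^{-1}(\varepsilon\kappa)^{d+1}(\varepsilon\kappa)^{-d}\Theta(\varepsilon)=C\varepsilon^2\Theta(\varepsilon).$$
Integrating in $\kappa$ proves the lemma. ∎

**1.4 Lemma.** $\lim_{\varepsilon\to0}J(\varepsilon)=T_D(f\,da_1\wedge\dots\wedge da_d)$.

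**Proof.** Apply (1.4) to $\partial_\varepsilon I$, expand, and let $\kappa\to0$ as above. The convergence is locally uniform in $\varepsilon$, and we get
$$J'(\varepsilon)=\pi^{d/2}\varepsilon(-\varepsilon)^d\sum_{k+l=d}\big\langle[D,f]e_0,W^{(k)},De_0,W^{(l)}\big\rangle_{\varepsilon^2D^2}.\tag{1.6}$$

Choose an odd smooth function $\chi$, nonnegative on $\mathbf R_+$, zero on $[0,1]$, and equal to $\lambda-1$ for $\lambda\ge2$. Put $D_R=F+\chi(D/R)$. Then
$$|D_R|\ge\max(1,|D|/2R),\qquad\|[\chi(D/R),a]\|\le C\|[D,a]\|/R.$$
Let $J_R$ be defined by $D_R$ in place of $D$. The operator $RD_R-D$ has finite rank and is a function of $D$. Hence (1.5) shows that $J_R(R\varepsilon)-J(\varepsilon)=O(\varepsilon^d)$ for fixed $R$. Moreover $J_R(\infty)=0$.

In formula (1.6) for $J_R'$, split each of the $d+1$ commutators as $[F,\cdot]+[\chi(D/R),\cdot]$. Consider a term with $m\ge1$ factors of the second kind, and put $q=(d+1)/m$ and $p=d+\frac12$. The other commutators lie in $\mathcal L^{d+1}$, so Hölder's inequality bounds this term by
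$$C\varepsilon^dR^{-m}\big(\operatorname{Tr}e^{-q\varepsilon^2D_R^2/2}\big)^{1/q}\le C\varepsilon^de^{-\varepsilon^2/4}R^{-m}(R/\varepsilon)^{p/q}.$$
Since $p/q<m\le d+1$, this is integrable on $(0,\infty)$, and its integral tends to zero as $R\to\infty$.

The terms with $m=0$ are bounded by $C\varepsilon^de^{-\varepsilon^2/2}$. The functions of $D_R$ which they contain converge strongly to the same functions of $F$. Put $W_F=\sum[F,a_j]u_j$. As $Fe_0$ commutes with $W_F$, the sum of these terms tends to
$$-\pi^{d/2}\varepsilon(-\varepsilon)^d\,\frac{e^{-\varepsilon^2}}{d!}\operatorname{Str}(F[F,f]W_F^d).$$
Thus $J(0+)$ exists and equals $-\int_0^\infty J_R'\,d\varepsilon$ for every $R$. Letting $R\to\infty$ and using $\int_0^\infty\varepsilon^{d+1}e^{-\varepsilon^2}d\varepsilon=\frac12\Gamma(\frac d2+1)$, we obtain (1.2). ∎

**Remark.** A noninvertible $D$ becomes invertible after adding a finite dimensional summand and making an arbitrarily small perturbation on the kernel. This changes neither $J(0+)$ nor $\varphi$.

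Let $D$ be the Dirac operator of a closed spin manifold $M$, and let $x=g$ be a smooth map $M\to\mathbf R^n$. Then (1.5) and the leading term of the heat kernel give $T_D=g_\#[M]$, for the appropriate sign convention on $\gamma$ or $D$, which we adopt. By mollification the same holds for Lipschitz $g$.

We now pass from heat kernels to the Dixmier trace. Let $\mathcal B$ be the C$^*$-algebra of bounded norm continuous families $A=(A_\varepsilon)_{0<\varepsilon\le1}$ in $B(\mathcal H)$. It contains $h=(h_\varepsilon)$ and the constant families. Let $\mathcal I$ be the normed ideal of families with
$$\sup_{0<r<1}\ (1+|\log r|)^{-1}\int_r^1\varepsilon^{d-1}\|A_\varepsilon\|_1\,d\varepsilon<\infty.$$
On $\mathcal I$ define
$$\theta(A)=\lim_{p\downarrow d}\ \omega\Big(\frac d{\log k}\int_{k^{-1/p}}^1\varepsilon^{d-1}\operatorname{Tr}A_\varepsilon\,d\varepsilon\Big).$$
The limit exists by monotonicity for $A\ge0$, hence always. The functional $\theta$ is a bounded positive trace, and it equals $\lim_{\varepsilon\to0}\varepsilon^d\operatorname{Tr}A_\varepsilon$ when this limit exists.

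**1.5 Lemma.** *We have $h^s\in\mathcal I$ for $s>0$, and $\liminf_{\varepsilon\to0}\Theta(\varepsilon)<\infty$. For every positive $b\in B(\mathcal H)$,*
$$N\pi^{d/2}\,\theta(bh)\le c(d)\,\varphi(b).$$

**Proof.** Let $\lambda_i$ be the eigenvalues of $D$, ordered by modulus. Compute the trace in an eigenbasis, and extend the integral to $(0,\infty)$ for the first $k$ eigenvectors. This gives
$$\int_{k^{-1/p}}^1\varepsilon^{d-1}\operatorname{Tr}(bh_\varepsilon)\,d\varepsilon\le\tfrac12\Gamma(\tfrac d2)\,\sigma_k\big(|D|^{-d/2}b|D|^{-d/2}\big)+\|b\|\sum_{i>k}e^{-k^{-2/p}\lambda_i^2}.$$
The last sum tends to zero, because $|\lambda_i|\ge C^{-1}i^{1/q}$ for $d<q<p$. The operator inside $\sigma_k$ has the same singular values as $b^{1/2}|D|^{-d}b^{1/2}$, so its Dixmier trace is $\varphi(b)$. All the assertions follow, the first two by taking $b=1$ and rescaling $D$. ∎

The ideal generated by the $h^s$, $s>0$, equals its own square. With the scalar product $\theta(A^*B)$ it is a Hilbert algebra, modulo null vectors. So $\mathcal B$ is represented by left multiplication in a von Neumann algebra $\mathcal M$, on which $\theta$ becomes a faithful normal semifinite trace. We keep the same names for the images.

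Families tending to zero in norm are represented by zero. Since $\|[h_\varepsilon,a]\|=O(\varepsilon)$, the algebra $\mathcal A$ commutes in $\mathcal M$ with $h$, and hence with its support projection $P$. The automorphisms $\operatorname{Ad}e^{it\cdot x}$ of $P\mathcal MP$ therefore preserve the faithful normal functional $\theta(h\,\cdot)$. By the mean ergodic theorem, their averages over large cubes in $\mathbf R^n$ converge strongly to a conditional expectation $E$ onto the commutant of $\mathcal A$, which preserves this functional. Put
$$X_a=i[D,a],\qquad Z(a)=E(PX_aP),\qquad\gamma'=i^{d(d-1)/2}\gamma.$$
Then $Z$ is a derivation, its values commute with $\mathcal A$, and $\|Z(a)\|\le\|[D,a]\|$.

**1.6 Lemma.**
$$T_D(f\,da_1\wedge\dots\wedge da_d)=N\pi^{d/2}\sum_\sigma\operatorname{sgn}\sigma\int_{\Delta_d}\theta\big(\gamma'fh^{s_0}Z(a_{\sigma1})h^{s_1}\cdots Z(a_{\sigma d})h^{s_d}\big)\,ds.$$

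**Proof.** The operator family in (1.5) is a bounded $\mathcal I$-valued function of $s$, continuous on the open simplex. So $\theta$ commutes with the integral, and Lemma 1.4 gives the formula with the derivation $\delta(a)=PX_aP$ in place of $Z$.

For fixed $s$ the integrand is a cup product of derivations, because $h$ commutes with $\mathcal A$. Changing one of them by an inner derivation changes the product by a Hochschild coboundary. Since $\mathcal A$ is commutative, a coboundary has zero antisymmetrization.

For a unitary $v\in\mathcal A$, the identity $\delta(va)=\delta(av)$ gives
$$v\delta(a)v^*-\delta(a)=[\delta(v)v^*,a].$$
We may therefore replace $\delta$ by its averages under $\operatorname{Ad}e^{it\cdot x}$. Passing to the bounded strong limit gives the result. ∎

**Proof of Theorem 1.2.** Write $T=T_D$. It is real by Lemmas 1.3 and 1.4. In Lemma 1.6 a function $f\ge0$ commutes with every factor. Hölder's inequality, applied with the powers $(fh)^{s_i}$, and Lemma 1.5 give
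$$|T(f\,da_1\wedge\dots\wedge da_d)|\le c(d)\,\varphi(f)\prod_j\|[D,a_j]\|.\tag{1.7}$$
Hence $T$ has finite mass. Being closed, it is a normal current.

Next we compute its slices. Let $a:\mathbf R^n\to\mathbf R^d$ be a coordinate projection, take $\kappa=1/\varepsilon$, and put
$$S_\varepsilon(y)(f)=\operatorname{Str}(fe^{-L^2}),\qquad w_\varepsilon(y)=\operatorname{Tr}e^{-L^2/2}.$$
Let $\varepsilon\to0$ along a sequence on which $\Theta$ is bounded. By (1.3), the $w_\varepsilon$ are bounded in $L^1(\mathbf R^d)$. They tend to zero in $L^1$ outside a fixed ball, since there $H\ge\varepsilon^2D^2+|y|^2/4\varepsilon^2$. By (1.4),
$$|S_\varepsilon(y)(f)|\le\|f\|\,w_\varepsilon(y),\qquad|\partial_{y_j}S_\varepsilon(y)(f)|\le\|[D,f]\|\,w_\varepsilon(y).$$
By Rellich's theorem and a diagonal argument, we may assume that $S_\varepsilon(\cdot)(f)$ converges in $L^1$ and almost everywhere, for every polynomial $f$ with rational coefficients. By Fatou's lemma $w=\liminf w_\varepsilon$ is integrable.

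Fix a point $y$ of convergence with $w(y)<\infty$, and a subsequence on which $w_\varepsilon(y)$ is bounded. Then $L$ has a bounded number of eigenvalues in $[-3,3]$. So there is $r=r_\varepsilon\in[1,2]$ such that the distance of $\pm r$ from the spectrum is bounded below. The projection $Q=1_{[-r,r]}(L)$ is even and has bounded rank. The Riesz integral gives $\|[Q,f]\|=O(\varepsilon)$, and $H\le L^2+C$ gives $\|(a_j-y_j)Q\|=O(\varepsilon)$.

Write $e^{-\lambda^2}-1_{[-r,r]}(\lambda)=\lambda g(\lambda)$, where $|g(\lambda)|\le Ce^{-\lambda^2/2}$. Since $L$ is odd,
$$S_\varepsilon(y)(f)-\operatorname{Str}(fQ)=\operatorname{Str}(fLg(L))=\tfrac12\operatorname{Str}([f,L]g(L))=O(\varepsilon).$$
Compress the $x_i$ to the even and odd parts of the range of $Q$. Along a further subsequence these matrices converge to two commuting selfadjoint tuples, whose joint eigenvalues lie in $a^{-1}(y)$. Therefore $\lim S_\varepsilon(y)(f)=S(y)(f)$, where $S(y)$ is a finite integer combination of point masses in $a^{-1}(y)$, of total variation at most $w(y)$.

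By Lemmas 1.3 and 1.4,
$$T(f\,da_1\wedge\dots\wedge da_d)=\int S(y)(f)\,dy$$
for polynomials, and hence for all continuous $f$. By uniqueness of disintegration, $S(y)$ is the slice of $T$ by $a^{-1}(y)$ for almost every $y$.

White's theorem [15] states that a real flat chain of finite mass is rectifiable if almost all its zero dimensional slices by coordinate projections are countable sums of point masses. Thus $T=m\vec T\,\mathcal H^d|_E$ with $E$ rectifiable and $m$ real. The coefficients of the slices are the values $\pm m(z)$. Every tangent plane projects injectively on some coordinate plane, so the area formula shows that $m$ is almost everywhere an integer.

Finally apply (1.7) to a countable dense family of orthonormal systems $\ell_1,\dots,\ell_d$ of linear functions. We get $|\langle\ell_1\wedge\dots\wedge\ell_d,\vec T\rangle|\,\|T\|\le c(d)\mu$ for each of them. As $\vec T$ is a simple unit $d$-vector, taking the supremum gives $\|T\|\le c(d)\mu$. ∎

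In particular, if $T_D\ne0$, then $\varphi\ne0$ and the joint spectrum contains a rectifiable set of positive $\mathcal H^d$-measure. The theorem also has a form without coordinates.

**1.7 Corollary.** *Let $(\mathcal A,D,\mathcal H)$ be a $d^+$-summable $K$-cycle with $\mathcal A$ commutative and unital. Let $Y$ be the spectrum of the norm closure of $\mathcal A$, and suppose that Connes' distance*
$$\rho(z,z')=\sup\{|a(z)-a(z')|:\ a=a^*,\ \|[D,a]\|\le1\}$$
*is a metric inducing its topology. Then (1.2) is the restriction to $\mathcal A$ of an integral cycle $T$ on $(Y,\rho)$ in the sense of [1], and $\|T\|\le c(d)\mu$.*

**Proof.** Choose $a_1,a_2,\dots$ uniformly dense in the set defining $\rho$. Put $p_n=(a_1,\dots,a_n)$, and let $T_n$ be the integral cycle of this tuple. Give $\mathbf R^n$ the maximum norm. The gradient of a 1-Lipschitz function then has $\ell^1$-norm at most one, so (1.7) bounds the metric mass of $T_n$ by $c(d)p_{n*}\mu$.

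Define a 1-Lipschitz map $r_n:\mathbf R^n\to C(Y)$ by $r_n(t)=\|t-p_n(\cdot)\|_\infty$. The maps $r_np_n$ take values in a fixed compact set, and converge uniformly to the isometric embedding $z\mapsto\rho(z,\cdot)$. Integral cycles of bounded mass supported in a compact set have a subsequence converging to an integral cycle [1, Theorems 5.2 and 8.5]. Let $T$ be such a limit of $r_{n\#}T_n$. By lower semicontinuity it lives on the image of $Y$, and $\|T\|\le c(d)\mu$.

The 1-Lipschitz function $\tilde a_i(u)=\min_Y(a_i+u)$ satisfies $\tilde a_ir_np_n=a_i$ for $n\ge i$. Hence $T$ is given by (1.2) on the $a_i$, and by continuity on all of $\mathcal A$. ∎

## 2. Trace properties of K-cycles of least volume

Let $M$ be a closed connected oriented Riemannian manifold of dimension $d$. Consider a $d^+$-summable $K$-cycle over $\mathcal A=C^\infty(M)$ such that
$$\|[D,f]\|\le\|\nabla f\|_\infty\qquad\text{for all real }f.\tag{2.1}$$
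An isometric embedding makes it a contractive $K$-cycle on some $\mathbf R^n$. By Theorem 1.2 and the constancy theorem [8, 4.1.31], $T_D=m[M]$ for an integer $m$, which we call the degree. We orient $M$ so that $m\ge0$. The functional on $\Omega(\mathcal A)$ studied in [3] is
$$\tau(f_0\,df_1\cdots df_k)=\varphi(f_0X_{f_1}\cdots X_{f_k}).$$

**2.1 Theorem.** *Under (2.1) we have $c(d)\varphi(1)\ge m\operatorname{Vol}(M)$. If equality holds, then $\varphi$ is a hypertrace on the algebra generated by $\mathcal A$ and $[D,\mathcal A]$. In particular $\tau$ is a trace on $\Omega(\mathcal A)$, and*
$$c(d)\,\tau(f_0\,df_1\cdots df_k)=m\int_Mf_0\,\operatorname{tr}\big(\mathrm{cl}(\nabla f_1)\cdots\mathrm{cl}(\nabla f_k)\big)\,d\mathrm{vol}.$$

Here $\mathrm{cl}$ is the irreducible Clifford representation at each point, with $\mathrm{cl}(\xi)^2=|\xi|^2$, and $\operatorname{tr}$ is normalized. For odd $d$ we take the representation in which $i^{d(d-1)/2}\mathrm{cl}(t_1)\cdots\mathrm{cl}(t_d)=1$ on oriented orthonormal frames.

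**Proof.** The inequality is contained in Theorem 1.2. Assume equality, so that $c(d)\mu=m\,\mathrm{vol}$. We may suppose $m>0$.

For a bounded Borel tangent field $\xi:M\to\mathbf R^n$ put $Z(\xi)=\sum\xi_iZ(x_i)$, using the Borel calculus of $x$ in $\mathcal M$. Since the $Z(x_i)$ commute with $x$, we have $Z(f)=Z(\nabla f)$ and $\|Z(\xi)\|\le\sup|\xi|$. Choose a Borel oriented orthonormal frame $t_1,\dots,t_d$, and put $Z_j=Z(t_j)$. By normality, Lemma 1.6 extends to forms with Borel coefficients. Hence
$$m\operatorname{Vol}(M)=N\pi^{d/2}\sum_\sigma\operatorname{sgn}\sigma\int_{\Delta_d}\theta(\gamma'h^{s_0}Z_{\sigma1}\cdots Z_{\sigma d}h^{s_d})\,ds\le N\pi^{d/2}\theta(h)\le c(d)\varphi(1).$$
Both inequalities must be equalities. By the second one and Lemma 1.5,
$$N\pi^{d/2}\theta(bh)=c(d)\varphi(b)\qquad\text{for all }b\in B(\mathcal H),\tag{2.2}$$
since a positive functional vanishing at $1$ is zero. By the first one and continuity,
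$$\operatorname{sgn}\sigma\ \theta(\gamma'h^{s_0}Z_{\sigma1}h^{s_1}\cdots Z_{\sigma d}h^{s_d})=\theta(h)$$
for every $\sigma$ and every $s$ in the closed simplex, with $h^0=P$.

At a vertex this gives $\gamma'Z_{\sigma1}\cdots Z_{\sigma d}=(\operatorname{sgn}\sigma)P$, because $\theta(h\,\cdot)$ is faithful on $P\mathcal MP$. Each $Z_j$ is a selfadjoint contraction and can be placed last in this product. So $Z_j^2=P$, and comparing permutations shows that the $Z_j$ anticommute. Taking $s_{d-1}=s_d=\frac12$, we now get $\theta(Z_jh^{1/2}Z_jh^{1/2})=\theta(h)$, that is, $\|[Z_j,h^{1/2}]\|_2=0$. Thus $Z$ is a Clifford action commuting with $h$.

It remains to prove that the derivation $R(f)=X_fP-Z(f)$ vanishes. Suppose that $f$ is real, $|\nabla f|\le1$ on $M$, and $|\nabla f|=1$ on an open set $V$. Since $E$ preserves $\theta(h\,\cdot)$,
$$\theta(1_Vh)\ge\|X_f1_Vh^{1/2}\|_2^2=\|Z(f)1_Vh^{1/2}\|_2^2+\|R(f)1_Vh^{1/2}\|_2^2.$$
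The first term on the right equals $\theta(1_Vh)$. Hence $R(f)1_V=0$.

Fix $z\in M$, and say that $g$ is *good* if $R(g)1_V=0$ for some neighbourhood $V$ of $z$. Cutting off the distances from $d$ suitable points near $z$, we obtain functions $f_1,\dots,f_d$ of the above kind. They are coordinates at $z$, and they are constant outside an arbitrarily small ball. By the Leibniz rule and polynomial approximation, every smooth function of $f_1,\dots,f_d$ is good.

If $g$ vanishes near $z$ and $|\nabla g|\le1$, choose the ball disjoint from its support. Then $f_1$ and $f_1+g$ are both good, and so is $g$. Every smooth function is a linear combination of functions of these two types. As $z$ is arbitrary, $R=0$ by compactness.

Consequently $X_f$ commutes with $P$ and with $h$, and (2.2) gives the hypertrace property. Moreover $\tau$ factors through a trace on the sections of a bundle of full matrix algebras. Such a trace is determined by its restriction $\mu$ to the centre, which proves the formula. ∎

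## 3. K-cycles with a prescribed current

**3.1 Theorem.** *Let $T$ be an integral $d$-cycle in $\mathbf R^n$ and let $\eta>0$. There is a contractive $K$-cycle on $\mathbf R^n$ with*
$$T_D=T,\qquad c(d)\,\varphi(1)\le\mathbf M(T)+\eta.$$

Together with Theorem 1.2, this gives the formula for the mass stated in the introduction. We use three lemmas.

**3.2 Lemma.** *Let $x$ and $\gamma$ act on a Hilbert space $\mathcal K$. Let $D_k$, $k\le\infty$, define $K$-cycles on invariant subspaces $\mathcal H_k$, and let $B_k$ be $D_k^{-1}$ extended by zero. If $\|[D_k,x_i]\|$ and $\|B_k\|_{d+1/2}$ are bounded and $B_k\to B_\infty$ in norm, then $T_{D_k}\to T_{D_\infty}$ weakly.*

**Proof.** Put $F_k=\operatorname{sgn}B_k$. In the formula $[F_k,f]=\frac1\pi\int[B_k(1+isB_k)^{-1},f]\,ds$ the integrand is bounded by $C/(1+s^2)$. So the commutators converge in norm, and by (1.1) in $\mathcal L^{d+1}$. Also $F_k\to F_\infty$ strongly on $\mathcal H_\infty$, which contains the ranges of the limit commutators. Hence the traces (1.2) converge. ∎

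Suppose that the joint spectrum of $x$ lies in a closed $d$-manifold, or in the $d$-skeleton of a cubical grid. By the constancy theorem, the integral cycles supported there form a discrete group. By Theorem 1.2, the current is then constant along any path $D_t$ with the above bounds and with $D_t^{-1}$ norm continuous. We call such a path *admissible*.

A cubical chain of level $j$ is an integer combination of cells of the grid of side $2^{-j}$. In the next two lemmas $\mathbf M=\mathbf M(T)>0$, and $C$ depends only on $n$ and $d$.

**3.3 Lemma.** *There are cubical $(d+1)$-chains $Q_j$ of level $j\in\mathbf Z$, supported in a fixed ball, such that $Q_j$ is a sum of at most $C\mathbf M2^{jd}$ oriented cubes. The cycles $P_i=\sum_{j\le i}\partial Q_j$ have mass at most $C\mathbf M$ and converge to $T$.*

**Proof.** The deformation theorem [8, 4.2.9] gives $T=P_j+\partial S_j$. Here $P_j$ is cubical of level $j$, $\mathbf M(P_j)\le C\mathbf M$, $\mathbf M(S_j)\le C2^{-j}\mathbf M$, and the supports lie within $C2^{-j}$ of that of $T$.

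We also use this theorem in the form of [16], where a chain is sent to its intersection numbers with a slightly translated dual grid. This operation commutes with $\partial$, fixes cubical chains, and for a suitable translation increases mass at most by a factor $C$. Applied to $S_{j-1}-S_j$, it gives $Q_j$ with $\partial Q_j=P_j-P_{j-1}$ and $\mathbf M(Q_j)\le C2^{-j}\mathbf M$. For very negative $j$ the mass bounds force $P_j=0$ and $Q_j=0$. ∎

**3.4 Lemma.** *There is a contractive $K$-cycle on $\mathbf R^n$ with $T_D=T$ and $\varphi(1)\le C\mathbf M$.*

The direct sum of Dirac operators on the boundaries of all these cubes may have about $\lambda^d\log\lambda$ eigenvalues below $\lambda$. We remove the logarithm by cancelling opposite faces at high frequencies.

**Proof.** *Step 1: tori and paired cells.* Let $(p,r):\mathbf R/4\mathbf Z\to\partial[0,1]^2$ be the parametrization by arc length, starting from a vertex. Define
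$$\Phi(t)=\big(p(t_1),\dots,p(t_d),\max_kr(t_k)\big),\qquad\Phi:(\mathbf R/4\mathbf Z)^d\to\partial[0,1]^{d+1}.$$
On a unit cell of the torus, call $t_k$ vertical if $r(t_k)$ is not constant. There are three cases.

- If two coordinates are vertical, $\Phi$ is invariant under the reflection of the cell which exchanges their values of $r$.
- If exactly one is vertical and another has $r\equiv1$, then $\Phi$ is invariant under reflection of the vertical coordinate.
- Otherwise $\Phi$ maps the cell isometrically onto a face.

Cells of the first two kinds are called *folded*, and the others *flat*. The bottom face is covered once, so $\Phi$ has degree $\pm1$. By scaling, each oriented cube $q$ occurring in $Q_j$ gives a torus $\mathbf T_q$ of side $2^{2-j}$, said to be of level $j$. It comes with a uniformly Lipschitz map $\Phi_q$ such that $\Phi_{q\#}[\mathbf T_q]=\partial q$.

We pair cells by induction on the level $i$. Each folded cell is paired with itself. Now take the flat cells of the tori of level $i$, together with the dyadic children of the cells left free at level $i-1$. Among these, pair two cells having the same image and opposite orientations, as long as this is possible. The remaining cells are *free* at level $i$.

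The free cells push forward to $P_i$ without cancellation. Hence there are at most $C\mathbf M2^{id}$ free cells, and at most $C\mathbf M2^{id}$ paired cells, of level $i$. Paired cells have disjoint interiors. Each pair carries an orientation reversing isometry $\rho$ which intertwines the maps to $\mathbf R^n$.

*Step 2: wavelets.* We use the tensor product Meyer basis [12, Chapter 3]. Its elements $\psi_v$ of level $i$ are indexed by their centres $v\in2^{-i-1}\mathbf Z^d\setminus2^{-i}\mathbf Z^d$. They are Schwartz functions with Fourier support in $\frac{2\pi}3\le2^{-i}|\xi|_\infty\le\frac{8\pi}3$. The one dimensional factors are even about their centres, so an isometry $\rho$ preserving $2^{-i}\mathbf Z^d$ carries $\psi_v$ to $\psi_{\rho v}$.

On a torus of level $j$, the periodizations of levels $i\ge j-2$ and the normalized constant form an orthonormal basis. We give the constant the centre $0$ and the level $j-2$.

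Let $S$ be the spinor space and $\mathcal K=\bigoplus_qL^2(\mathbf T_q)\otimes S$. Let $D_q$ be the Fourier multiplier $\mathrm{cl}(\xi)$, replaced on constants by $2^j\mathrm{cl}(\nu)$ for some unit vector $\nu$. Put $F_q=\operatorname{sgn}D_q$ and $F_0=\bigoplus F_q$. For $|t|\le1$ and $v$ of level $i$, integration by parts in $\xi$ gives
$$\|(F_q|D_q|^t)_{vw}\|\le C_l\,2^{it}\,(1+2^i\operatorname{dist}(v,w))^{-l}\qquad\text{for every }l.\tag{3.1}$$
These entries vanish if the levels of $v$ and $w$ differ by more than one. The same statements hold for the matrices on $\mathbf R^d$, and the entries on the torus are their sums over the lifts of $w$.

Define diagonal operators by $\Lambda\psi_v=2^i\psi_v$ and $f(x)\psi_v=f(\Phi_q(v))\psi_v$. Each level is finite, so $\Lambda^{-1}$ is compact.

*Step 3: the operator.* Let $\delta(v)$ be the distance from $v$ to the complement of the open paired cells, and put $b(v)=\log_2\max(1,2^i\delta(v))$. For a large constant $K$, define diagonal operators by
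$$\alpha(v)=\min\big(1,(b(v)/K-1)_+\big),\qquad\beta=1-\alpha.$$
For equal or adjacent levels we have $|b(v)-b(w)|\le1+\log_2(1+2^i\operatorname{dist}(v,w))$. So (3.1) and Schur's test give $\|[F_0,\alpha]\|\le C/K$.

For each pair of cells, write the linear part $O$ of $\rho$ as a product of an odd number of reflections, using a single one for a folded cell. Let $s_\rho$ be the product of the Clifford multiplications by their unit normals. Then $s_\rho\,\mathrm{cl}(\xi)s_\rho^{-1}=-\mathrm{cl}(O\xi)$.

For $v$ in the first cell of the pair with $b(v)>0$, put $U(\psi_v\otimes u)=\psi_{\rho v}\otimes s_\rho u$, and use the inverse on the second cell. Put $U=0$ where $b=0$. Then $U$ is selfadjoint, $U^2=1$ where $b>0$, and $U$ commutes with $x,\Lambda,\alpha$. It is odd when $d$ is even.

In $\alpha F_0\alpha$, keep only the Euclidean entries joining two points of the same lifted cell. The resulting matrix anticommutes with $U$. The omitted terms join points at distance at least $2^{K-i}$, so their total norm is $O(2^{-K})$. Consequently
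$$G=\beta F_0\beta+\alpha U\alpha\qquad\text{satisfies}\qquad G^2=\beta^4+\alpha^4+O(1/K).$$
Fix $K$ so that $G^2\ge1/16$. We may assume that this also holds with $t\alpha$ and $1-t\alpha$ in place of $\alpha$ and $\beta$, for all $t\in[0,1]$.

Let $\mathcal H$ be spanned by the $\psi_v\otimes S$ with $\beta(v)\ne0$. It reduces $G$, and $G=U$ on $\mathcal H^\perp$. Define $D$ on $\mathcal H$ by
$$D^{-1}=\Lambda^{-1/2}G^{-1}\Lambda^{-1/2}.\tag{3.2}$$
The operator $A_f=\beta\Lambda^{1/2}[F_0,f]\Lambda^{1/2}\beta$ has norm at most $C\operatorname{Lip}f$, by (3.1) and Schur's test. Since $[f,D^{-1}]=D^{-1}A_fD^{-1}$, the function $f$ preserves the domain of $D$, and $[D,f]=A_f$.

Now we count the $v$ of level $i$ with $\beta(v)\ne0$. A torus of level $i+1$ or $i+2$ contains boundedly many of them, and so does a free cell of level $i$. The others lie in a paired cell of some level $j\le i$, within $2^{2K-i}$ of its boundary. Their total number is therefore at most
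$$C\mathbf M2^{id}+C\sum_{j\le i}\mathbf M2^{jd}\,2^{(i-j)(d-1)}\le C\mathbf M2^{id}.$$
By (3.2), the $k$-th singular value of $D^{-1}$ is at most $C(\mathbf M/k)^{1/d}$. Dividing $D$ by a constant, we get a contractive $K$-cycle with $\varphi(1)\le C\mathbf M$.

*Step 4: the current.* Let $D^{(k)}$ be obtained by using only the cubes and pairs of level at most $k$. The above estimates hold uniformly in $k$, and the matrices $G^{(k)}$ and $G$ agree on vectors of level at most $k-3$. Hence their inverses on $\mathcal H^{(k)}$, extended by zero, converge strongly to that of $G$ on $\mathcal H$. As $\Lambda^{-1/2}$ is compact, Lemma 3.2 gives $T_{D^{(k)}}\to T_D$. So it suffices to prove that $T_{D^{(k)}}=P_k$.

Only finitely many tori now occur, and the joint spectrum lies in the $d$-skeleton of a grid. Add back the summand $\Lambda U$, which commutes with $x$ and so has zero current. Replacing $\alpha$ by $t\alpha$ gives an admissible path to $\Lambda^{1/2}F_0\Lambda^{1/2}$. By (3.1), using $\Lambda^{-t/2}F_q|D_q|^t\Lambda^{-t/2}$ in place of $G$ gives a second admissible path, ending at $\bigoplus D_q$.

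We are left with a single torus and the representation $f^\flat\psi_v=f(v)\psi_v$ of $C(\mathbf T_q)$. We claim that it gives the same current as the representation by multiplication. Embed $\mathbf T_q$ in $\mathbf R^{2d}$ by its basic characters $g$. At high levels, the matrix of $g^\flat-g$ only joins levels differing by at most two, and it satisfies the bound (3.1) with $t=-1$. So $|D_q|(g^\flat-g)$ is bounded, and clearly so is $[|D_q|,g]$.

Let $\mathsf s_1,\mathsf s_2,\mathsf s_3$ be the Pauli matrices. For the representation $f^\flat\oplus f$, graded by $\gamma\otimes\mathsf s_3$ if $d$ is even, the path
$$\cos t\ D_q\otimes\mathsf s_3+\sin t\ |D_q|\otimes\mathsf s_1$$
is therefore admissible. At $t=0$ its current is the difference of the two currents. At $t=\pi/2$ the sign of the operator is $\mathsf s_1$, and its commutators are $(f-f^\flat)\otimes i\mathsf s_2$. Then (1.2) vanishes, because $\operatorname{tr}(\mathsf s_1\mathsf s_2^{d+1})=0$ for odd $d$ and $\operatorname{tr}_S\gamma=0$ for even $d$. This proves the claim.

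Thus (1.2), evaluated on the $f_j^\flat$, equals $\int_{\mathbf T_q}f_0\,df_1\wedge\dots\wedge df_d$. Since $\|[D_q,f^\flat]\|\le C\operatorname{Lip}f$, this extends to Lipschitz functions. The torus therefore contributes $\Phi_{q\#}[\mathbf T_q]=\partial q$, and the sum over $q$ is $P_k$. ∎

**Proof of Theorem 3.1.** The zero current is obtained with $x=0$ and a $D$ with rapidly growing eigenvalues, so let $T\ne0$. Fix $\varepsilon>0$. Below, $O(\varepsilon)$ may depend on $T$.

By Federer's approximation theorem [8, 4.2.20], there are an integral polyhedral chain $P$ near the support of $T$ and a $C^1$ diffeomorphism $\Psi$ of $\mathbf R^n$ with
$$\operatorname{Lip}\Psi^{\pm1}\le1+\varepsilon,\qquad\mathbf M(P-\Psi_\#T)+\mathbf M(\partial P)\le\varepsilon.$$
Subtracting the cone over $\partial P$, we may assume that $P$ is a cycle and $\mathbf M(P-\Psi_\#T)=O(\varepsilon)$.

Write $P$ as a sum, without cancellation, of oriented simplices of a triangulation. For each of them take a copy of $\partial\Delta_{d+1}$, mapped affinely to the boundary of the cone over that simplex. The lateral facets cancel in pairs. For each pair, remove the same slightly smaller simplex from the interior of both facets, and glue along the two boundaries.

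The result $M$ is a union of spheres with orientable 1-handles, so it is bi-Lipschitz to a smooth closed spin manifold. It carries a Lipschitz map $g_0$ with $g_{0\#}[M]=P$, whose Jacobian has integral at most $\mathbf M(P)+\varepsilon$.

Modify $\Psi^{-1}g_0$ on a set of arbitrarily small measure, keeping the Lipschitz constant bounded, to get a $C^1$ map $g$. We can arrange that $\mathbf M(T-g_\#[M])=O(\varepsilon)$ and that the Jacobian of $g$ has integral at most $\mathbf M(T)+O(\varepsilon)$. The pullback of the Euclidean metric by $g$ is continuous. It is therefore dominated by a smooth Riemannian metric of volume at most $\mathbf M(T)+O(\varepsilon)$.

Take the Dirac operator of this metric, made invertible by a small perturbation and slightly rescaled. With $x=g$ it is a contractive $K$-cycle with current $g_\#[M]$ and $c(d)\varphi(1)\le\mathbf M(T)+O(\varepsilon)$. Form its direct sum with the $K$-cycle which Lemma 3.4 provides for $T-g_\#[M]$, if this cycle is not zero. Currents and volumes add, and the theorem follows for small $\varepsilon$. ∎
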